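# Ergodicity of Hard Balls in Curved Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any number $N\ge2$ of hard balls on a closed negatively curved manifold form an ergodic system, in fact a completely hyperbolic K-flow, provided that the radii are non-degenerate and the collision graph is connected. The same holds on every closed real-analytic manifold of nonpositive curvature without Euclidean factor.

## 1. Introduction

### The Model and the Theorem

Let $X$ be a closed connected Riemannian manifold of dimension $d\ge2$ of one of two kinds:

**(a)** the metric is $C^\infty$ and has negative sectional curvature;

**(b)** the metric is real analytic and has nonpositive sectional curvature, and the universal cover has no Euclidean de Rham factor.

Consider $N$ balls with masses $m_i>0$ and radii $r_i>0$, where $r_i+r_j<\operatorname{inj}X$ for $i\ne j$. Their centers follow geodesics, and they collide elastically. This is the billiard in
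$$\{q\in X^N:\ \operatorname{dist}(q_i,q_j)\ge r_i+r_j\ \text{ for } i\neq j\}$$
for the metric $\sum m_i|dq_i|^2$. We fix a connected component $\mathbf Q$ of this set and study the unit speed flow $S^t$ with its Liouville probability measure $\mu$.

The radii are *non-degenerate* if, in every configuration of any subset of the balls, some velocities separate all touching pairs at a positive rate. The *collision graph* of $\mathbf Q$ joins $i$ and $j$ if these two balls, and no other pair, touch at some point of $\mathbf Q$. If this graph is disconnected, the energies of its components are conserved and the flow is not ergodic.

**Theorem.** *Let $X$ satisfy (a) or (b), let $N\ge2$, and let the masses be arbitrary and the radii non-degenerate. If the collision graph of $\mathbf Q$ is connected, then the flow is ergodic. Moreover, it is a K-flow, and all Lyapunov exponents except that of the flow direction are nonzero.*

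**Remark.** By Lemma 5.1, almost all radii are non-degenerate. If $2\sum r_i<\operatorname{inj}X$, the hypotheses on the radii and on the graph hold automatically, and $\mathbf Q$ is the whole configuration space.

**Remark.** Class (b) contains all compact locally symmetric spaces of noncompact type. In higher rank one ball is not ergodic, but two already are. The condition on the Euclidean factor cannot simply be omitted, since on $X'\times S^1$ the momentum along the circle is conserved.

### Some Historical Notes

Sinai [24] conjectured that hard balls on a flat torus are ergodic once the obvious integrals are fixed, and he proved this for two disks [25]. The local ergodic theorem of Sinai and Chernov [26], refined in [14], led through the case of three balls [15] to Simányi's solution for all $N$ [21, 22]. For a flat box, Simányi [20] treated two balls. Smirnov [27] recently excluded additional polynomial integrals in a box under the same condition on the collision graph as ours.

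Less is known in curved space. Krámli, Simányi and Szász [13] proved ergodicity of dispersing billiards without focal points on surfaces, a one-particle result. Burago, Ferleger and Kononenko bounded the number of collisions in semi-dispersing billiards on manifolds [5], and the topological entropy in nonpositive curvature [6]. We know of no earlier proof of ergodicity even for two disks on a hyperbolic surface.

The flat theory does not apply directly. Its local ergodic theorem was established in higher dimensions for Euclidean billiards with algebraic walls; see [1] and the survey [28]. There is also no center of mass reduction, and $X^N$ has many flat directions even in case (a).

### The Strategy of the Proof

Section 2 fixes the language. Section 3 shows that long stable leaves are abundant. We follow the scheme of the tail bound in [26, 14], but make all measure estimates at the moment of the singularity, so that algebraicity is not needed. The Chernov–Sinai Ansatz is replaced by the weaker requirement that neutral vectors be *tangent* to the singularities. Section 4 turns this into a criterion for the K-property.

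Section 5 computes the neutral vectors of hard balls. Section 6 verifies the criterion by induction on $N$, using the ball avoiding method of [15] and [20, §4]. The Appendix treats balls in a hyperbolic polyhedron.

## 2. Prerequisites

### Tables

Let $\mathbf X$ be a complete smooth manifold of nonpositive curvature and dimension $n\ge2$. Let $g_e$ be finitely many smooth functions on it. A *table* is a compact connected component $\mathbf Q$ of $\{g_e\ge0\ \forall e\}$ such that $\operatorname{Hess}g_e\ge0$ near the *face* $\mathbf Q\cap\{g_e=0\}$ and the following conditions hold. Call $e$ *active* at $q$ if $g_e(q)=0$.

**(T1)** At each $q\in\mathbf Q$ some vector $w$ has $dg_e(w)>0$ for all active $e$.

**(T2)** Any two active differentials are independent. The points with three active faces lie in countably many submanifolds of codimension at least 3.

**(T3)** The unit vectors $v$ over $\mathbf Q$ with $g_e=dg_e(v)=\operatorname{Hess}g_e(v,v)=0$ lie in countably many submanifolds of codimension at least 3 in the unit tangent bundle.

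A table may have no faces. By (T1), $\mathbf Q$ is a Lipschitz domain, so its interior is connected. Let $\mathbf M$ be the unit tangent bundle of the interior, and put $D=\dim\mathbf M=2n-1$ and $\Phi=S^1$.

An orbit segment is *regular* if each of its contacts with the boundary is transversal and involves one face. Condition (T1) implies the non-degeneracy assumption of [5]. By the local collision bound proved there and compactness, a regular segment of length 1 has at most $n_0$ collisions, for a constant $n_0$. By convexity, a geodesic leaving a face transversally cannot meet that face again within a fixed short time.

We shall often use the following consequence of invariance and Fubini's theorem:
$$\mu\{x:\ \text{the orbit spends time at least } s \text{ in } B \text{ during } [-2,2]\}\le 4\mu(B)/s. \tag{2.1}$$

### Neutral Vectors and Sufficiency

The flow preserves the contact form $\alpha$ and the form $\omega=d\alpha$. A vector of $\ker\alpha$ is a pair $(J,J')$ orthogonal to the velocity $v$, and it evolves as a Jacobi field. At a collision with the face $e$ there is a number $a$, the *advance*, such that
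$$\hat J=J^--av^-=J^+-av^+$$
is tangent to the face. We have $|J^+|=|J^-|$, and $\langle J,J'\rangle$ jumps by a positive multiple of $\operatorname{Hess}g_e(\hat J,\hat J)$. Between collisions,
$$\langle J,J'\rangle'=|J'|^2-\langle R(J,v)v,J\rangle\ge0 .$$
Thus **$|J(t)|^2$ is convex**.

A vector is *neutral* on a regular segment if $|J|$ is constant there. Equivalently, $J$ is parallel between collisions and $\operatorname{Hess}g_e(\hat J,\hat J)=0$ at each collision. The segment is *sufficient* if it has no nonzero neutral vector. A sufficient infinite segment contains a sufficient finite one.

If $x$ has a regular forward orbit, let $L^+(x)\subset\ker\alpha$ be the space of Jacobi fields bounded for $t\ge0$. By convexity these are the fields with $|J|$ nonincreasing. Such a field is determined by $J(0)$, and every limit of the Lagrangian spaces $\{J(T)=0\}$ as $T\to\infty$ lies in $L^+(x)$. So $L^+(x)$ is Lagrangian. Define $L^-(x)$ by reversing time. For a regular sufficient orbit, $L^+\oplus L^-=\ker\alpha$.

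**Lemma 2.2.**

*(i) If the segment of $x_0$ over $[a,b]$ is sufficient, there is $\lambda<1$ such that, at all points near $x_0$, every field with $|J|$ nonincreasing on $[a,b]$ satisfies $|J(b)|\le\lambda|J(a)|$.*

*(ii) If $x_0$ is forward regular and $\theta>0$, there is $T$ such that, at all points near $x_0$, every vector with $|J|$ nonincreasing on $[0,T]$ makes an angle less than $\theta$ with $L^+(x_0)$, in a fixed chart.*

*(iii) Near any point of $\mathbf M$, vectors with $|J|$ nonincreasing on a fixed interval $[0,s]$ satisfy $|J'(0)|\le C|J(0)|$.*

**Proof.** Take a limit of unit vectors violating the claim. We obtain, respectively, a nonzero neutral vector, a forward bounded field outside $L^+(x_0)$, or a nonzero field vanishing on $[0,s]$. □

### Thin Sets and Singularities

A subset of $\mathbf M$ is *thin* if it is covered by countably many smooth images of closed cubes of dimension $D-2$. A locally closed set $F$ is *negligible* if it is null and each of its points has arbitrarily small neighborhoods $B$ with $B\setminus F$ connected. Compact thin sets have zero $(D-1)$-dimensional measure, so they are negligible.

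Let $\Sigma\subset\mathbf M$ be a smooth hypersurface tangent to the flow. Then $T\Sigma=\ker\omega(\xi,\cdot)$ for a *characteristic vector* $\xi=(J,J')\in\ker\alpha$, unique up to scale. Call $\Sigma$ *positive* if $\langle J,J'\rangle>0$ everywhere, and *negative* if $\langle J,J'\rangle<0$ everywhere. This use of the sign is familiar from [21]. Time reversal exchanges the two kinds, and hypersurfaces of opposite kinds meet transversally.

The *tangent states* $\{g_e=dg_e(v)=0\}$ and the *corner states* $\{g_e=g_{e'}=0\}$ over $\mathbf Q$ are compact subsets of submanifolds of dimension $D-2$. Measures of sets of such states refer to volume in these submanifolds. A state is *simple* if it is one of the following:

- a tangent state with one active face and $\operatorname{Hess}g_e(v,v)>0$;
- a corner state with two active faces and $dg_e(v),\,dg_{e'}(v)<0$.

**Lemma 2.3.** *Suppose that the first singularity of $x$ is a simple state, reached at time $t_0$. The points near $x$ that reach a nearby simple state at a nearby time form a negative hypersurface, whose characteristic field has $|J|$ nonincreasing up to the singularity. All other forward singular points form a thin set.*

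*Consequently, the forward singular points of a positive hypersurface are covered by countably many compact sets of zero area.*

**Proof.** The geodesic flow is not tangent to the manifold of simple states, so it sweeps out a hypersurface. We pull this back along the regular part of the orbit. Its tangent vectors in $\ker\alpha$ satisfy $\langle J(t_0),\nu\rangle=0$, where $\nu\ne0$ is orthogonal to $v$ and lies in the span of the active gradients. Hence the characteristic field has data $(0,\nu)$ at time $t_0$. Convexity gives the first assertion.

By (T2) and (T3), the other possible first singular states lie in countably many submanifolds of dimension at most $D-3$. They sweep out a thin set. The last assertion follows by transversality. □

### Stable Leaves

From now until the end of Section 4 we assume:

**(C1)** Almost every orbit is sufficient.

The theory of Katok and Strelcyn [11, Parts I, II] applies to $\Phi$ if there is a closed set $A$, containing the singularities and the boundary, with two properties. Its $\epsilon$-neighborhood must have measure $O(\epsilon^c)$ for some $c>0$. Off $A$, the first two derivatives of $\Phi^{\pm1}$ must be bounded by a negative power of the distance to $A$, up to a constant.

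To construct $A$, let $\beta(x)$ be the smallest of the following: the number 1; the values of $g_e$ at times $0,\pm1$; and the values of $g_e+|dg_e(v)|$ and $g_e+g_{e'}$, $e\ne e'$, during $[-1,1]$. Put $\beta=0$ if this segment is singular. An orbit on which one of the last two quantities falls below $\epsilon$ spends time $\epsilon$ in a set of measure $O(\epsilon^2)$. Hence $\mu\{\beta<\epsilon\}=O(\epsilon)$ by (2.1).

The segment has boundedly many collisions, each with $|dg_e(v)|\ge\beta(x)$. The implicit function theorem therefore gives constants $b,c,C$ such that, on the ball of radius $c\beta(x)^b$ about $x$, we have $\beta\ge\beta(x)/2$ and the derivatives in question are at most $C\beta(x)^{-b}$.

For each $k\ge0$ choose a maximal $2^{-k}$-separated subset of $\{\beta\le2^{-k}\}$, and let $A$ be the union of these finite sets and $\{\beta=0\}$. Then $A$ is closed and $\operatorname{dist}(x,A)\le2\beta(x)$. The sets with $2^{-k}\ge\sqrt\epsilon$ contribute $O(\epsilon^{D/2})$ to the measure of its $\epsilon$-neighborhood. The rest of that neighborhood lies in $\{\beta\le2\sqrt\epsilon+C\epsilon^{1/b}\}$. Both properties follow.

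By (C1), Lemma 2.2(i),(iii) and the theorems of Birkhoff and Oseledets, the exponents on $L^+$ are negative almost everywhere. Likewise those on $L^-$ are positive. So the flow is completely hyperbolic, and [11] gives the following.

**(K1)** Almost every $x$ has a local stable disk of dimension $n-1$. Its orbit returns infinitely often to a compact subset of $\mathbf M$ on which these disks have uniform size. The forward regular points whose iterates eventually lie in the disks of $\Phi^kx$ form an immersed manifold, the *leaf* $W^s(x)$. Its points and tangent vectors contract exponentially.

**(K2)** A null set meets almost every leaf in a set of zero leaf volume.

**(K3)** If $T$ is a $C^1$ submanifold of dimension $n$ and $T_0\subset T$ has zero volume, then almost no leaf meets $T$ transversally at a point of $T_0$.

The same holds for unstable leaves. Note that $T_yW^s(x)=L^+(y)$.

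A *stable curve* is a curve in a leaf, and its *length* is $\int|J|$. The flow does not increase this length, and the length bounds the distance in $\mathbf Q$ between the endpoints. Let $r^s(x)$ be the supremum of the radii of the compact closed balls about $x$ in $W^s(x)$. Define $r^u$ similarly.

## 3. Long Leaves Are Abundant

Here is our substitute for the Ansatz.

**(C2)** At almost every point of every positive hypersurface $\Sigma$, the vectors neutral on the whole forward orbit are tangent to $\Sigma$.

Assume (C1) and (C2). Let $x_0\in\mathbf M$ be regular on $[a,\infty)$ and sufficient on $[a,b]$, where $a\le0<b$. Let $U\Subset U_1\Subset\mathbf M$ be neighborhoods of $x_0$, so small that Lemma 2.2(i),(iii) hold on $U_1$ and all points of $\overline{U_1}$ are regular on $[0,3]$.

**Key Lemma 3.1.** *For every $\epsilon>0$ there is a compact set $\Lambda\subset\overline{U_1}$ with these properties.*

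*(i) Near each of its points, $\Lambda$ lies in a single hypersurface of the kind described in Lemma 2.3.*

*(ii) For all small $\delta$, every $x\in U$ with $r^s(x)<\delta$, outside a set of measure at most $\epsilon\delta$, is joined to $\Lambda$ by a half-open stable curve of length less than $\delta$.*

We prepare the proof with two lemmas.

**Lemma 3.2.** *Fix $L\ge1$ and let $\delta$ be small. Suppose that $x$ is forward regular, that $z$ has its first singularity at time $t_0\ge1$, and that their positions are $\delta$-close on $[t_0-1,t_0]$. Then, within $[t_0-\sqrt\delta,t_0]$, the orbit of $x$ does one of the following:*

*(A) it spends time $\delta$ in a set $\{g_e+g_{e'}\le CL\delta\}$;*

*(B) it spends time $c\sqrt\delta$ in a set $\{g_e\le C\delta,\ |dg_e(v)|\le C\sqrt\delta\}$;*

*(C) for some $s=2^iL\delta\le\sqrt\delta$ with $i\ge0$, it spends time $cs$ in a set $\{g_e\le C\delta,\ |dg_e(v)|\le C\delta/s,\ g_{e'}\le Cs\}$.*

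*Here $e\neq e'$, and $c,C$ depend only on the table.*

**Proof.** If $z$ hits a corner, (A) holds. Otherwise $z$ touches a face $e$ tangentially, after a free flight of length $\tau$. If $\tau<\sqrt\delta$, this flight began on another face $e'$. If $\tau<L\delta$, we again have (A).

In the remaining cases, put $s=\sqrt\delta$ if $\tau\ge\sqrt\delta$, and otherwise choose $s=2^iL\delta\in(\tau/2,\tau]$. On $[t_0-s,t_0]$ we have $g_e\le Cs^2$ along $z$, hence $g_e\le C\delta$ along $x$. This interval contains a free flight of $x$ of length $s/(n_0+1)$. On that flight Taylor's formula gives $|dg_e(v)|\le C(\delta/s+s)\le 2C\delta/s$. This is (B) or (C). □

By (T2), the three kinds of sets have measures $O(L^2\delta^2)$, $O(\delta^{3/2})$ and $O(\delta^2)$. So (2.1) bounds the measures of the points performing (A), (B), (C) during $[-2,2]$ by
$$CL^2\delta,\qquad C\delta,\qquad \sum_s C\delta^2/s\le C'\delta/L. \tag{3.3}$$

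For a simple state $p$ and small $\sigma>0$, let $p^{-\sigma}$ be the state $\sigma$ time units earlier. Define a smooth function $\varphi$ near $p^{-\sigma}$ by following the *free* geodesic in $\mathbf X$:

- in the tangent case, $\varphi$ is the local minimum of $g_e$;
- in the corner case, $\varphi$ is the value of $g_{e'}$ at the moment when $g_e=0$.

Then $\{\varphi=0\}$ is the hypersurface of Lemma 2.3. Call $p$ *tame* if, for all small $\sigma$, the backward orbit of $p^{-\sigma}$ is regular and $d\varphi$ vanishes on its neutral vectors. If this holds for one small $\sigma$, it holds for all smaller ones. By Lemma 2.3, (C2) and time reversal, almost every simple state is tame.

Call a tangent state *good* if it is simple and tame. Call a corner state $(q,v)$ *good* if exactly two faces are active, no vector $v'$ obtained from $v$ by finitely many reflections in them is tangent to either, and every such $(q,v')$ that is simple is tame. Reflections preserve measure, so almost all tangent and corner states are good.

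**Lemma 3.4.** *Let $p$ be good and $\eta>0$. There are a number $\sigma\in\{1,\frac12,\frac14,\dots\}$, a time $T$, a neighborhood $O_p$ of $p$, and finitely many tame states $p'$ with compact neighborhoods $V_{p'}$ of $p'^{-\sigma}$, such that:*

*(i) a regular orbit that is in $O_p$ at some moment was, $\sigma$ time units earlier, in a fixed compact subset of the interior of some $V_{p'}$;*

*(ii) the points of $V_{p'}$ fly freely for time $\sigma/2$ and are regular on $[-T,0]$, and those with a singularity in $[0,2\sigma]$ satisfy $\varphi=0$;*

*(iii) on $V_{p'}$, every $w\in\ker\alpha$ with $|J|$ nonincreasing on $[-T,\sigma/2]$ satisfies $|d\varphi(w)|\le\eta\sigma^2|J(-T)|$.*

**Proof.** If $p$ is tangent, take $p'=p$. Nearby orbits meet the boundary at most once in a short time, and they do so almost tangentially. This gives (i) and the last clause of (ii).

Let $p=(q,v)$ be a corner state. Choose $\sigma$ small. Within time $2\sigma$, an orbit passing near $p$ sees only the two faces and has boundedly many collisions. Its velocities are therefore close to finitely many of the vectors $v'$, and are uniformly transversal to both faces.

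Follow such an orbit backward from distance $h$ to $q$. Unless $dg_e$ and $dg_{e'}$ are both negative on its velocity, it meets a face within time $O(h)$. Thus after total time $O(h)$ it is near a simple state $p'=(q,v')$, and it then flies freely for the rest of the time $\sigma$. This gives (i).

Now follow a point near $p'^{-\sigma}$ forward. If its first contact is not at the corner, it stays regular until time $2\sigma$. Indeed, tangency is excluded by transversality, and a flight from a face to the corner would return to that face. This gives the last clause of (ii). The other clauses hold for small $V_{p'}$, since $p'$ is tame.

If (iii) failed for every $T$ and every neighborhood, we could normalize violating vectors by $|J(-T)|=1$ and pass to a limit, using Lemma 2.2(iii). The limit would be a vector at $p'^{-\sigma}$ with $d\varphi\ne0$, whose $|J|^2$ is bounded, convex and nonincreasing on $(-\infty,0]$. Such a function is constant, which contradicts tameness. We choose $T$ and $V_{p'}$ first and $O_p$ last. □

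**Proof of Key Lemma 3.1.** *Step 1: short leaves end at singularities.* Let $x\in U$ be typical, with $r^s(x)<\delta$. There is a half-open stable curve $\gamma$ from $x$, of length less than $\delta$, that has no limit in the leaf. By Lemma 2.2(iii), it converges to some $z\in U_1$.

Let $\ell(t)$ be the length of $S^t\gamma$. Whenever $\Phi^ix\in U$, the curve $\Phi^i\gamma$ lies in $U_1$. If also $i+a\ge0$, then
$$\ell(i+b)\le\lambda\,\ell(i+a). \tag{3.5}$$
By recurrence, $\ell(t)\to0$. If $z$ were forward regular, then by (K1) some iterate of $\gamma\cup\{z\}$ would lie inside a local stable disk. So $\gamma$ would converge in the leaf, which it does not.

Hence $z$ has a first singular time $t_0>3$. For $t\le t_0$ the positions of $x$ and $z$ are $\ell(t)$-close.

*Step 2: many returns.* Put $k=\lfloor t_0\rfloor$, and let $j$ be the number of integers $i\in[0,k]$ with $\Phi^ix\in U$. For fixed $j$, the point $x$ is recovered from $\Phi^kx$ as its $j$-th most recent visit to $U$. Since $\Phi$ preserves $\mu$, for every measurable $E$,
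$$\text{the points } x \text{ with a given } j \text{ and with } \Phi^kx\in E \text{ lie in a set of measure at most } \mu(E). \tag{3.6}$$

Applying (3.5) on disjoint intervals gives $\ell(k-1)\le C\lambda_1^j\delta$ with $\lambda_1<1$. Use Lemma 3.2 with $L=1$ and with this bound in place of $\delta$. By (3.3) and (3.6), the points with a given $j$ lie in a set of measure $C\lambda_1^j\delta$. Fix $j_0$ such that those with $j>j_0$ contribute at most $\epsilon\delta/2$.

*Step 3: few returns.* Let $\eta>0$, and fix $L\ge 1/\eta$. Alternative (C) then accounts for measure $C\eta\delta$.

Choose a finite union $O$ of sets $O_p$ that covers all tangent and corner states except a set of measure $\eta/L^2$. The uncovered states form a compact set. Therefore, for small $\delta$, the parts of the sets in (A) and (B) lying outside $O$ have measures at most $C\eta\delta^2$ and $C\eta\delta^{3/2}$. By (2.1), the points performing (A) or (B) outside $O$ account for measure $C\eta\delta$.

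In every other case, $S^{t_1}x$ lies in one of the chosen sets $O_p$ for some $t_1\in[t_0-\sqrt\delta,t_0]$. By Lemma 3.4, for small $\delta$ the curve $S^{t_1-\sigma}\gamma$ lies in some $V_{p'}$, and $\varphi(S^{t_1-\sigma}z)=0$.

Suppose that $t_1-\sigma\ge T$. Integrating Lemma 3.4(iii) along the curve gives
$$|\varphi(S^{t_1-\sigma}x)|\le\eta\sigma^2\delta .$$
Let $B_h$ be the set of states whose free geodesic meets $\{g_e=0,\ |g_{e'}|\le h\}$ or $\{dg_e(v)=0,\ |g_e|\le h\}$, for some faces, near $\mathbf Q$ and within time 2. These pieces of hypersurfaces have area $O(h)$, so $\mu(B_h)\le Ch$. Our orbit spends time $\sigma/2$ in $B_{\eta\sigma^2\delta}$. By (2.1) this accounts for measure $C\eta\sigma\delta$, and the sum over all dyadic $\sigma$ is at most $2C\eta\delta$.

All these measures refer to $\Phi^kx$, and the constants do not depend on $\eta$. By (3.6), the corresponding points $x$ with $j\le j_0$ lie in a set of measure $Cj_0\eta\delta$. Choose $\eta$ so that this is at most $\epsilon\delta/2$.

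*Step 4: the set $\Lambda$.* For the remaining points, $t_1-\sigma<T$. Thus $z$ belongs to the compact set
$$\Lambda=\overline{U_1}\cap\bigcup S^{[-T,0]}\big(V_{p'}\cap\{\varphi=0\}\big),$$
where the union is finite. On each member of the union, the first singular time and the first singular state are continuous. The members are compact, so these functions are continuous on $\Lambda$. Lemma 2.3 now gives (i). □

**Corollary 3.7.** *Fix a chart at $x_0$ and a number $R>0$. Let $U$ be a sufficiently small coordinate cube about $x_0$, divided into cubes of side $\rho$. As $\rho\to0$, only $o(\rho^{1-D})$ of these cubes have $r^s<R\rho$ almost everywhere.*

**Proof.** Given $\theta>0$, shrink $U_1$ according to Lemma 2.2(ii). The tangent vectors of stable curves and the characteristic vectors along $\Lambda$ are then $\theta$-close to the Lagrangian space $L^+(x_0)$. So stable curves make angles $O(\theta)$ with the tangent hyperplanes along $\Lambda$.

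Apply the key lemma with $\delta=R\rho$. By (i) and compactness, the part of $\Lambda$ within $O(\rho)$ of a given small cube lies within $o(\rho)$ of one such hyperplane. The points of the cube that are joined to $\Lambda$ therefore lie in a slab of width $C\theta R\rho+o(\rho)$. Choose $\theta$, independently of $\epsilon$, so that the slab has less than half the measure of the cube.

A cube with $r^s<R\rho$ almost everywhere then has half of its measure in the exceptional set. There are at most $C\epsilon R\rho^{1-D}$ such cubes, and $\epsilon$ is arbitrary. □

## 4. A Criterion for Ergodicity

Let $f$ be a measurable function on an open set $\Omega\subset\mathbf M$. Call $f$ *$s$-invariant* if, for some $\ell>0$ and after removing a null set, it takes equal values at points joined in $\Omega$ by a stable curve shorter than $\ell$. Define *$u$-invariance* similarly. Call $f$ *flow invariant* if, in small flow boxes, it is almost everywhere independent of the time coordinate.

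The induction will use two properties of a table.

- The **Hopf property**: on every connected open $\Omega$, a function with all three invariances is almost everywhere constant.
- The **crossing property**: for every positive hypersurface $\Sigma$ and every $\ell>0$, a set of points of positive measure lies on stable curves shorter than $\ell$ that cross $\Sigma$ transversally.

**Proposition 4.1.** *Suppose that a table satisfies (C1), (C2) and the following two conditions.*

**(C3)** *Every positive hypersurface contains a point whose forward orbit is regular and sufficient.*

**(C4)** *The points whose full orbit is regular but not sufficient are covered by countably many negligible sets.*

*Then it has the Hopf and crossing properties, and its flow is a completely hyperbolic K-flow.*

**Proof.** Complete hyperbolicity was shown in Section 2. We shall use the following consequence of Lemma 2.2(ii). Near $x_0$, the leaf of a point with $r^s\ge R\rho$ contains a graph of arbitrarily small slope over a ball of radius $cR\rho$ in $L^+(x_0)$, centered at the projection of that point.

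*The crossing property.* Take $x_0\in\Sigma$ as in (C3). The characteristic vector of $\Sigma$ is not in $L^+(x_0)$, and $L^+(x_0)$ is Lagrangian. So $L^+(x_0)$ is transversal to $\Sigma$. For large $R$ and small $U$, every graph as above that starts in a $\rho$-cube meeting $\Sigma$ crosses $\Sigma$ transversally. At least $c\rho^{1-D}$ cubes meet $\Sigma$, and Corollary 3.7 finishes the argument.

*Local constancy.* Let $f$ have the three invariances, and let $x_0\in\Omega$ have a regular sufficient orbit. Choose Darboux coordinates $(s,u,t)$ centered at $x_0$, with $\alpha=dt+u\cdot ds$, such that $L^+(x_0)$ and $L^-(x_0)$ are the $s$-space and the $u$-space.

Fix a large integer $K$, then $R\gg K$, and then a small cube $U$. Call a point *$s$-long* if $r^s\ge R\rho$, and *$u$-long* if $r^u\ge R\rho$. A $\rho$-cube is *good* if both kinds of points have positive measure in it. By Corollary 3.7 and time reversal, only $o(\rho^{1-D})$ cubes are not good.

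Let $x$ be $s$-long and $y$ be $u$-long, at distance $O(K\rho)$. The projections of their graphs to the $(s,u)$-space meet transversally. Hence
$$x'=S^\tau y'\quad\text{for some } x'\in W^s(x),\ y'\in W^u(y)\text{ and small }\tau. \tag{4.2}$$
For almost every pair $(x,y)$, the points $x'$ and $y'$ avoid any prescribed null set. Indeed, by Fubini and (K2), that set has zero volume in the flow-out of the graph of almost every $y$. Then (K3) applies to $x'$, and the argument for $y'$ is symmetric. Thus $f(x)=f(y)$ for almost every pair.

It follows that $f$ takes a single value at almost all long points of any chain of adjacent good cubes. The proportion of coordinate rows of cubes that contain a bad cube tends to zero. Two independent random cubes can be joined along $D$ rows, each uniformly distributed among the rows of its direction. With probability tending to one they are therefore joined by a good chain. Since the long points fill $U$ in the limit, $f$ is almost everywhere constant on $U$.

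*The Hopf property.* Let $W$ be the relatively closed set of points of $\Omega$ near which $f$ is not almost everywhere constant. By the preceding step, Lemma 2.3 and (C4), $W$ is covered by countably many compact sets. Each of them lies in a negligible set or in a positive or negative hypersurface.

If $W\ne\emptyset$, Baire's theorem gives a point of $W$ near which $W$ lies in one such set or hypersurface $F$. If $F$ is negligible, $f$ is constant near that point. If $F$ is a hypersurface, $f$ is constant on each side of it. The two constants agree by (K2) and the crossing property or its time reversal. Both conclusions contradict the definition of $W$. So $W$ is empty and $f$ is constant.

*The K-property.* Take a finite partition with piecewise smooth boundaries. By Borel–Cantelli, almost every orbit eventually keeps a distance $k^{-2}$ from these boundaries at time $k$. So the future tail sets of the partition are $s$-invariant, and its past tail sets are $u$-invariant. The two tails agree modulo null sets, and for a refining generating sequence of partitions they generate the Pinsker algebra of $\Phi$ [19]. Hence Pinsker functions are $s$- and $u$-invariant. Invariant functions are Pinsker functions, so the Hopf property gives ergodicity.

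We finish with the contact argument of [10]. Let $f$ be a bounded Pinsker function mollified along the flow, and let $\pi(x)$ be the continuous function $t\mapsto f(S^tx)$. The map $\pi$ is $s$- and $u$-invariant. By ergodicity, the closed group of periods of $\pi(x)$ is the same for almost all $x$.

Choose two good cubes that differ by $K\rho$ in each of the coordinates $s_1,u_1$ and agree in the others. In the $i$-th cube choose a typical $s$-long point $x_i$ and a typical $u$-long point $y_i$. By (4.2), $\pi(x_i)$ is the shift of $\pi(y_j)$ by some $\tau_{ij}$. So $\tau_{11}-\tau_{21}+\tau_{22}-\tau_{12}$ is a period.

Since $\alpha$ vanishes on leaves, this period equals $\pm\oint u\cdot ds$ around a quadrilateral in the four projected graphs. If their slopes are at most $\theta$, its absolute value is
$$\big(K^2+O(K+\theta K^2)\big)\rho^2 .$$
This is nonzero and arbitrarily small. Thus $\pi(x)$ is a constant function, and $f$ is constant by ergodicity. Mollified functions are dense, so the Pinsker algebra is trivial. □

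## 5. Connectedness Implies Sufficiency

### The Hard Ball Table

**Lemma 5.1.** *For non-degenerate radii, $\mathbf Q$ is a table. For fixed ratios of the radii, almost every admissible common scale is non-degenerate. If $2\sum r_i<\operatorname{inj}X$, the radii are non-degenerate, the configuration space is connected, and its collision graph is complete.*

**Proof.** Take $g_{ij}=\operatorname{dist}(q_i,q_j)-r_i-r_j$, smoothed away from its zero set. Let $\mathbf n$ be the unit tangent of the segment from $q_i$ to $q_j$, and let $Y$ be the Jacobi field along it with end values $w_i,w_j$. The second variation formula reads
$$\operatorname{Hess}g_{ij}(w,w)=\int\big(|Y'^\perp|^2-\langle R(Y,\mathbf n)\mathbf n,Y\rangle\big)\ge0 .$$
Consequently,
$$dg_{ij}(w)=\operatorname{Hess}g_{ij}(w,w)=0\quad\Longrightarrow\quad Y\text{ is parallel}. \tag{5.2}$$
In that case $w_i$ determines $w_j$. This gives (T3), with codimension $1+d$. Condition (T1) is assumed.

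In a linear relation among active differentials, no ball can occur in exactly one term. So two differentials are independent, and three can be dependent only if their pairs form a triangle with parallel contact directions at each vertex. Two contacts with parallel directions at a common ball already have codimension $d+1$. This proves (T2).

Put $h_{ij}=\operatorname{dist}(q_i,q_j)/(r_i+r_j)$. If the radii $tr_i$ are degenerate, then by convex separation some convex combination $\sum\lambda_e\,dh_e$ vanishes at a point where all the $h_e$ involved equal $t$. Thus $t$ is a critical value of $(q,\lambda)\mapsto\sum\lambda_eh_e(q)$ on $\{\sum\lambda_e=1\}$, and Sard's theorem applies.

For small radii we argue as in [4]. Let $h=\min h_{ij}$ on the connected space of $N$ distinct points. Where $h\le1$, every simple cycle of minimizing pairs is shorter than $\operatorname{inj}X$. So each connected group of minimizing pairs lifts to the universal cover. There, by convexity of distance, radial expansion from a point increases all its distances at a positive rate. This proves non-degeneracy.

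A partition of unity now gives a flow that strictly increases $h$ where $h\le1$. It preserves $\{h\ge1\}$ and pushes every path into that set, which is therefore connected. Finally, placing all the balls along one short geodesic realizes any single contact. □

### One Ball

For $v\in TX$, let $P(v)$ be the space of initial values of parallel Jacobi fields along a short piece of the geodesic of $v$. In case (a), $P(v)=\mathbb Rv$ for $v\ne0$. In case (b), the choice of the piece does not matter, by analyticity.

In case (b), rank rigidity [2, 7] and Eberlein's splitting theorem [8] show that a finite cover of $X$ is a Riemannian product
$$X_0\times X_1\times\dots\times X_k .$$
Here $X_0=\Gamma\backslash G/K$ is locally symmetric of noncompact type, and each $X_l$ with $l\ge1$ has rank one and dimension at least two. Either kind of factor may be absent, and we may take $G$ connected with trivial center. In case (a), put $X_1=X$.

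Let $Z\subset TX$ consist of the vectors whose lift has a non-regular component in $X_0$, or a component $v_l$ with $\dim P(v_l)>1$ for some $l\ge1$. The set $Z$ contains the zero vectors, and it is invariant under scaling and under the geodesic flow. For $v\notin Z$,
$$P(v)=\mathfrak a(v_0)\oplus\mathbb Rv_1\oplus\dots\oplus\mathbb Rv_k, \tag{5.3}$$
where $\mathfrak a(v_0)$ is tangent to the unique maximal flat through $v_0$.

**Lemma 5.4.**

*(i) $Z$ lies in countably many submanifolds of codimension at least two.*

*(ii) For $\mathbf n\notin Z$, the vectors $v\notin Z$ at the same point with $P(v)\cap P(\mathbf n)\ne0$ lie in finitely many proper subspaces, which locally depend smoothly on $\mathbf n$.*

*(iii) Each $X_l$ with $l\ge1$, viewed as a table without faces, satisfies (C1)–(C4).*

**Proof.** (i) In $X_0$, the vectors conjugate to a Weyl chamber wall have codimension at least one plus a root multiplicity, so at least two. Zero components also have codimension at least two. It remains to treat the unit vectors of higher rank in an analytic factor $X_l$.

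These vectors form a proper analytic set (compare [18]): it is the zero set of the determinant of $\int_0^1R_t^2\,dt$ on $v^\perp$, where $R_t$ is the parallel transported Jacobi operator. Suppose that this set has codimension one. The points near which it is a smooth hypersurface then form a nonempty invariant hypersurface $\Sigma$ of finite area.

Let $\xi$ be the characteristic vector of $\Sigma$. Since the flow preserves volume, its Jacobian on $\Sigma$ is $\|\xi(t)\|/\|\xi(0)\|$ in the Sasaki metric. Hence
$$\int_\Sigma\frac{\|\xi(t)\|+\|\xi(-t)\|}{\|\xi(0)\|}=2\operatorname{area}\Sigma\qquad\text{for all }t.$$
By Fatou's lemma and convexity, the characteristic field is parallel at almost every point, and so at every point.

Thus $\Sigma$ is tangent to all horizontal vector fields, and therefore to their iterated brackets. For an analytic metric these brackets span the horizontal directions together with the tangent space of the holonomy orbit [12, Ch. II, §10]. So the restricted holonomy group is not transitive on the sphere. By the Berger–Simons theorem [23], $X_l$ is locally reducible or locally symmetric of rank at least two. This contradicts rank one.

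(ii) By (5.3), a nonzero intersection occurs within one factor. For $l\ge1$ it forces $v_l\in\mathbb R\mathbf n_l$. For $l=0$, the vector $v_0$ commutes with some nonzero $c\in\mathfrak a(\mathbf n_0)$. Some root does not vanish on $c$, and $v_0$ is orthogonal to the corresponding root subspace of the tangent space. There are finitely many roots.

(iii) By the proof of (i), every segment of every orbit outside a compact thin set is sufficient. □

### Neutral Vectors of the Gas

The *clusters* of a regular orbit segment are the connected components of the graph of the collisions that occur on it.

**Key Lemma 5.5.** *There is a thin set $\Theta\subset\mathbf M$ with the following property. Let $x\notin\Theta$, and let $J$ be neutral on a regular segment through $x$. Then no velocity $v_i$ lies in $Z$, and:*

*(i) on each cluster $C$ with at least two balls, $J_i=a_Cv_i$ for one constant $a_C$;*

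*(ii) for each isolated ball, $J_i\in P(v_i)$.*

*In particular, a segment with a single cluster is sufficient.*

**Proof.** Call a collision of $i$ and $j$ *exceptional* if the contact direction lies in $Z$, or if both
$$P(v_i^-)\cap P(\mathbf n_i)\ne0\quad\text{and}\quad P(v_j^-)\cap P(\mathbf n_j)\neq0 .$$
Here $\mathbf n_i,\mathbf n_j$ are the contact directions at the two centers. The last two conditions concern different velocities. So, by Lemma 5.4, the exceptional collisions have codimension at least two in the $(D-1)$-dimensional manifold of collisions.

Let $\Theta$ consist of the points joined by a regular segment to an exceptional collision or to a state with some $v_i\in Z$. The latter condition persists during a free flight, so it can be tested at rational times. Hence $\Theta$ is thin.

Let $x\notin\Theta$. Neutrality gives $J_i\in P(v_i)$ on every free flight, which proves (ii). Consider a collision of $i$ and $j$ with advance $a$. By (5.2), $\hat J_i$ and $\hat J_j$ are the end values of a parallel Jacobi field along the contact segment. Therefore
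$$\hat J_i=J_i^--av_i^-\in P(v_i^-)\cap P(\mathbf n_i),$$
and likewise for $j$. One of these two vectors vanishes, and they have equal lengths, so both vanish.

Thus $J_i^\pm=av_i^\pm$ and $J_j^\pm=av_j^\pm$. The components of the other balls do not change at this collision. Since no ball is ever at rest, successive collisions of one ball have the same advance. This proves (i).

With a single cluster, $J=av$. Since $J\perp v$, we get $J=0$. □

## 6. Proof of the Theorem

We prove by induction on $N\ge2$ that $\mathbf Q$ satisfies (C1)–(C4). Proposition 4.1 then gives the Theorem. Assume the claim for all smaller systems with at least two balls. For $N=2$ this assumption is empty.

### The Decoupled Flow

For a set $C$ of balls, let $\mathbf Q_C$ be the component of its configuration space that contains the projection of $\mathbf Q$. Call a partition of the balls *admissible* if it has at least two classes and each $\mathbf Q_C$ has a connected collision graph. If an orbit segment has several clusters, they form an admissible partition.

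Fix an admissible partition. The *decoupled flow* on $\prod\mathbf Q_C$ lets balls of different classes pass through each other. We allow all energies, and we lift each isolated ball to the product cover of $X$. The statements proved below are local, so they descend from the cover. The decoupled flow is a product of factors of two kinds.

A *table factor* is a class with at least two balls, or a factor $X_l$, $l\ge1$, of an isolated ball. Its *shells* are its levels of positive speed, and its *central moves* are shifts of its own time. By induction, Lemma 5.4(iii) and Proposition 4.1, each shell is mixing and has the Hopf and crossing properties.

A *symmetric factor* is the factor $X_0$ of an isolated ball. Its regular vectors form the space $\Gamma\backslash G/Z_K(\mathfrak a)\times\mathfrak a^+$. We obtain a shell by fixing $H\in\mathfrak a^+$, and the flow on it is translation by $\exp tH$. This flow is mixing by the Howe–Moore theorem [9], because $\exp tH$ diverges in every simple factor of $G$.

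The central moves of a symmetric factor are the translations by $\exp\mathfrak a$. Its stable and unstable leaves are the horospherical orbits. These three smooth foliations together span the tangent space of the shell. So the Hopf property holds here too, with central moves in place of the flow. The central and stable directions span the Lagrangian space of all forward bounded Jacobi fields of $X_0$.

Let $\mathcal Y$ be the open set of states in which every factor has an interior position and lies in a shell. It is a product $I\times\prod_\kappa\mathbf M_\kappa$, where $I$ parametrizes the shells. By Key Lemma 5.5, it contains the lifts of all points of $\mathbf M\setminus\Theta$.

### Avoiding Sets

Let $F_+$ be the set of $y\in\mathcal Y$ for which no regular forward segment of the decoupled orbit reaches an overlap of two balls. Define $F_-$ using backward segments. These sets are closed in $\mathcal Y$ and invariant under scaling the velocity. If a true forward orbit is regular and has no collision between different classes, it agrees with the decoupled orbit, so its initial point lies in $F_+$.

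Since the collision graph of $\mathbf Q$ is connected, some point of $\mathbf Q$ has a single contact, between balls of different classes. It is an interior point of $\prod\mathbf Q_C$. So for some $\epsilon_0>0$, an open set of decoupled configurations has an overlap deeper than $\epsilon_0$.

Let $E_+$ be the set of states whose forward decoupled orbit is regular and reaches such an overlap. Define $E_-$ similarly. A product of mixing flows is ergodic, and each shell projects onto its configuration space. Therefore
$$E_+\text{ and }E_-\text{ have full measure in every product of shells.} \tag{6.1}$$
Short central moves and short stable curves change all future positions by a uniformly small amount. Therefore
$$\text{a short central move or stable curve in one factor cannot join }E_+\text{ to }F_+ . \tag{6.2}$$
The same holds for unstable curves, $E_-$ and $F_-$.

In the next two lemmas, a hypersurface of $\mathbf M$ is extended to all energies by scaling the velocity. This does not change its characteristic vectors at unit speed.

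**Lemma 6.3.** *Let $\Sigma$ be a hypersurface. At almost every point of $\Sigma\cap F_+$, all central directions, and the stable directions of the symmetric factors, are tangent to $\Sigma$.*

**Proof.** Each of these distributions is locally spanned by smooth vector fields. Suppose that one such field is transversal to $\Sigma$ on a subset of $F_+$ of positive area. The short flow-out of that subset has positive measure. By (6.2) it misses $E_+$, contrary to (6.1). □

**Lemma 6.4.** *$F_+$ contains no positive hypersurface.*

**Proof.** Suppose that $\Sigma\subset F_+$ is positive. Write its characteristic vector as $\xi=(\xi_\kappa)$, with $\xi_\kappa=(J_\kappa,J'_\kappa)$. By continuity, the tangencies of Lemma 6.3 hold everywhere on $\Sigma$.

For a symmetric factor, $\xi_\kappa$ is then $\omega$-orthogonal to the Lagrangian space of forward bounded fields. So it belongs to that space, and $\langle J_\kappa,J'_\kappa\rangle\le0$. Consequently some table factor $\kappa$ has $\langle J_\kappa,J_\kappa'\rangle>0$ on an open piece of $\Sigma$.

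The time shift of this factor is tangent to $\Sigma$, so $J'_\kappa\perp v_\kappa$. Freeze the shell parameters and the states of the other factors. For an open set of frozen values, the slice of $\Sigma$ is a positive hypersurface of $\mathbf M_\kappa$.

By (6.1) and Fubini, we can choose these values so that the slice of $E_+$ has full measure. The crossing property then gives a short stable curve from $E_+$ to $\Sigma\subset F_+$. This contradicts (6.2). □

**Lemma 6.5 (Ball Avoiding).** *The set $F=F_+\cap F_-$ is negligible in $\mathcal Y$, and its unit speed part is negligible in $\mathbf M$.*

**Proof.** The set is null by (6.1). Let $B=I_0\times\prod B_\kappa$ be a small product of balls in $\mathcal Y$. Let $\chi$ be the indicator of a component of $B\setminus F$, and fix $\iota\in I_0$.

By (6.2), short stable, unstable and central paths in one factor that start in $E_+\cap E_-$ miss $F$. So $\chi$ is constant along those that stay in $B$. By (6.1), Fubini and the Hopf property, $\chi$ is almost everywhere independent of each coordinate of the slice over $\iota$. It thus equals a constant $c(\iota)$ almost everywhere on that slice.

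The complement of $F$ in the slice is open and dense, and $\chi$ is locally constant on it. So $\chi=c(\iota)$ on all of that complement. Since $B\setminus F$ is open and meets every slice, $c$ is locally constant on $I_0$, hence constant. Therefore $B\setminus F$ is connected.

Normalizing the velocity is an open map that respects $F$. This gives the assertion at unit speed. □

### The Inductive Step

There are finitely many admissible partitions. By Key Lemma 5.5, a point outside $\Theta$ whose forward orbit is regular and not sufficient lies in one of the sets $F_+$. If its full orbit is regular and not sufficient, it lies in one of the sets $F_+\cap F_-$.

**(C1)** holds because $\Theta$, the singular points and the sets $F_+$ are null.

**(C2)** Almost every point of a positive hypersurface is forward regular and lies outside $\Theta$. If its forward orbit has one cluster, it has no nonzero neutral vectors. Otherwise the point lies in the set $F_+$ of its cluster partition. By Key Lemma 5.5 and (5.3), its neutral vectors are sums of central directions. Lemma 6.3 shows that these are tangent to the hypersurface almost everywhere.

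**(C3)** Suppose that a positive hypersurface contains no point with a regular sufficient forward orbit. By Lemma 2.3, it is covered by the sets $F_+$ and countably many nowhere dense compact sets. By Baire's theorem, an open piece of it lies in one $F_+$. This contradicts Lemma 6.4.

**(C4)** follows from Lemma 6.5 and the thinness of $\Theta$.

The induction is complete, and the Theorem is proved. □

## Appendix

### Balls in a Hyperbolic Polyhedron

**Theorem A.** *Let $N\ge1$ balls of arbitrary masses move in a compact convex polyhedron of $\mathbb H^d$, $d\ge2$, with elastic reflections at its walls. Fix the ratios of the radii. For almost every common scale, the flow on each component with a connected collision graph is a completely hyperbolic K-flow.*

**Proof.** Add the constraints $b(q_i)\ge r_i$, where $b$ is the signed distance to the hyperplane of a wall. We have $\operatorname{Hess}b=\tanh b\,(\langle\cdot,\cdot\rangle-db^2)$. So the new faces are convex, and (T3) fails on them only where $v_i=0$, a set of codimension $1+d$.

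Include the functions $b(q_i)/r_i$ in the Sard argument of Lemma 5.1. For almost every scale, the active normalized differentials of any subsystem then satisfy no linear relation with nonzero coefficient sum. This gives (T1).

It also shows that two or three wall normals of one ball are independent. Indeed, they are distinct unit vectors, and so are affinely independent. The only new dependent triple consists of two touching balls, each of which also touches a wall, with the contact direction parallel to the wall normals. This has codimension at least $d+1$, and (T2) follows.

For a single ball, every regular segment is sufficient because the curvature is negative. So (C1)–(C4) follow from Lemma 2.3, and an isolated ball is a table factor. A wall collision preserves the relation $J_i=av_i$, so Key Lemma 5.5 remains valid. Section 6 now applies without change. □
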